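\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\inr}{\operatorname{inr}}
\newcommand{\lnet}{l_{\mathrm{net}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}^1}

\begin{document}

\title{Spheres of small diameter without short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ and $\epsilon>0$ we construct a Riemannian $n$-sphere of diameter $1$ on which all closed geodesics are longer than $n-\epsilon$. Hence no multiple of the diameter bounds the length of the shortest closed geodesic in all dimensions, and the constant in Gromov's question, if finite, grows at least linearly. The same examples show that Rotman's bound for stationary geodesic nets is optimal up to a factor of $2$. We prove similar results for all closed manifolds of dimension at least $6$. On the $2$-sphere we obtain the ratio $\frac83-\epsilon$.
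\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold of diameter $d$, and let $l$ be the length of its shortest non-constant closed geodesic. A question going back to M.~Gromov \cite{Gr} asks whether $l\leq c(n)\,d$. If $M$ is not simply connected, then $l\leq 2d$ in every dimension. We show that the situation for spheres is very different.

\begin{theorem} \label{main}
For every $n\geq 2$ and $\epsilon>0$ there is a smooth Riemannian metric on $S^n$ with $l>(n-\epsilon)\,d$.
\end{theorem}

To our knowledge, it was not known before that the ratio $l/d$ can be large, or even exceed $3$, on any manifold. The theorem does not decide whether $c(n)$ is finite for a fixed $n\geq3$. That question remains open.

Most of the earlier work concerns $S^2$. C.~Croke \cite{Cr} proved $l\leq 9d$ there. The constant was lowered by M.~Maeda \cite{Ma}, and then to $4$ by A.~Nabutovsky and R.~Rotman \cite{NR1} and by S.~Sabourau \cite{Sa}. In non-negative curvature I.~Adelstein and F.~Vargas Pallete \cite{AV} obtained $3$. The conjecture $l\leq 2d$ from \cite{NR1} was disproved by F.~Balacheff, C.~Croke and M.~Katz \cite{BCK}. Their examples are Zoll metrics close to the round one, with $l/d$ slightly above $2$. In this dimension our method gives more than Theorem \ref{main}.

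\begin{theorem} \label{surface}
For every $\epsilon>0$ there is a smooth Riemannian metric on $S^2$ with $l>(\frac83-\epsilon)\,d$.
\end{theorem}

In higher dimensions, upper bounds are known for a larger class of objects. A \emph{stationary geodesic net} is a map of a finite connected graph with at least one edge into $M$, such that each edge is a non-constant geodesic and the outgoing unit tangent vectors at each vertex add up to zero. Loops and multiple edges are allowed. The length of a net is the sum of the lengths of its edges. Let $\lnet$ be the infimum of these lengths, so that $\lnet\leq l$.

Nabutovsky and Rotman \cite{NR2} bounded $\lnet/d$ by a constant of factorial growth in $n$, and Rotman \cite{R} improved this to $\lnet\leq(n+1)d$. Her argument attempts to fill a non-contractible sphere, and gives $\lnet\leq (q+1)d$, where $q=q(M)$ is the least $i$ with $\pi_i(M)\neq0$.

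It is convenient to normalize by the radius $\rad=\min_p\max_x\dist(p,x)$. Since $d\leq2\rad$, the next theorem contains Theorem \ref{main}.

\begin{theorem} \label{radius}
For every $n\geq2$ and $\epsilon>0$ there is a smooth Riemannian metric on $S^n$ with
$$\rad\leq 1,\qquad l>2n-\epsilon,\qquad \lnet>n+1-\epsilon .$$
\end{theorem}

So the supremum of $\lnet/d$ over all metrics on $S^n$ lies between $\frac{n+1}{2}$ and $n+1$. For other manifolds the dimension is replaced by the connectivity.

\begin{theorem} \label{general}
Let $M$ be a closed connected smooth manifold of dimension at least $6$, and let $q=q(M)$. For every $\epsilon>0$ there is a smooth Riemannian metric on $M$ with
$$\rad\leq 1,\qquad l>\sqrt2\,q-\epsilon,\qquad \lnet>\frac{q+1}{\sqrt2}-\epsilon .$$
\end{theorem}

Together with Rotman's bound, this determines the supremum of $\lnet/d$ on each such manifold up to a factor of $2\sqrt2$.

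Our starting point is the work of Y.~Liokumovich \cite{L1, L2}. Developing a construction of S.~Frankel and M.~Katz \cite{FK}, he glued the boundary of a hyperbolic disc to a tree and obtained surfaces of diameter $1$ on which every sweep-out contains a long cycle. Related examples on $S^3$ are due to O.~Alshawa and H.~Y.~Cheng \cite{AC}. These results make a particular min-max value large, and they leave room for other, short, critical points. We have to exclude all critical points at once.

We also begin with a Riemannian disc $D$, but we collapse its whole boundary to a point and smooth the result. For Theorem \ref{radius} the disc is a rounded $n$-simplex with a metric such that, up to small errors,
\begin{enumerate}
\item every point is within distance $1$ of the boundary;
\item the homotheties towards the vertices decrease all lengths;
\item a path that visits all $n+1$ facets has length at least $2n$.
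\end{enumerate}
Property (1) bounds the radius. By (2), a curve that avoids some facet can be shortened by moving it towards the opposite vertex. So a closed geodesic visits every facet, and (3) makes it long.

The use of (2) is modelled on a fact exploited by D.~Bezdek and K.~Bezdek \cite{BB}: a closed billiard trajectory in a convex body cannot be translated into the interior. Our smoothing is a form of the approximation of billiards by steep potentials, as in \cite{BG, AM}. The additional difficulty is that a geodesic may travel along the collapsed boundary at almost no cost.

We deal with this in Section 2. Spheres are treated in Sections 3 and 4, and general manifolds in Section 5.

\section{Collapsing the boundary of a domain}

Let $M$ be a closed connected manifold of dimension at least $2$. Let $D\subset M$ be a compact domain with smooth boundary, such that the closure of $M\setminus D$ is diffeomorphic to a closed ball. Let $g$ be a Riemannian metric on a neighbourhood of $D$, and let $\nu$ be the outward unit normal of $\partial D$. For a vector field $V$ put
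$$Q_V(e)=\langle\nabla_eV,e\rangle=\tfrac12(\mathcal L_Vg)(e,e).$$

We call a compact set $X\subset D$ \emph{movable} if there is a smooth vector field $V$ near $X$ such that $Q_V$ is negative definite at every point of $X$, and $\langle V,\nu\rangle>0$ on $X\cap\partial D$. A \emph{continuum} is a non-empty compact connected set, and $\HH$ denotes one-dimensional Hausdorff measure.

\begin{lemma} \label{collapse}
There are smooth metrics $g_\kappa$ on $M$, defined for small $\kappa>0$, and points $p_\kappa$ with the following properties.
\begin{enumerate}[(i)]
\item $g_\kappa=g$ on $D$, and the closure of $M\setminus D$ lies within $g_\kappa$-distance $o(1)$ of $p_\kappa$ as $\kappa\to0$.
\item If every continuum $X\subset D$ with $\HH(X)\leq L$ is movable, then $\lnet(g_\kappa)\geq L$ for all small $\kappa$.
\item If the image of every path in $D$ of length at most $L$ is movable, then $l(g_\kappa)\geq L$ for all small $\kappa$.
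\end{enumerate}
\end{lemma}

Let $\inr(D)=\max_{x\in D}\dist(x,\partial D)$. With distances measured in $D$, part (i) gives
\begin{equation} \label{raddiam}
\begin{aligned}
\rad(g_\kappa)&\leq\inr(D)+o(1),\\
d(g_\kappa)&\leq\max_{x,y\in D}\min\{\dist(x,y),\ \dist(x,\partial D)+\dist(y,\partial D)\}+o(1).
\end{aligned}
\end{equation}

We prove the lemma in three steps. Norms, gradients and the forms $Q_V$ refer to $g$. Constants $C$ do not depend on $\kappa$.

\medskip
\textbf{1. The metrics $g_\kappa$}

Let $s$ be the signed distance to $\partial D$, positive outside $D$. In a collar $|s|\leq s_0$ we have $g=ds^2+h_s$. Fix a smooth convex function $\Phi$ with $\Phi(t)=0$ for $t\leq0$ and $\Phi(t)=t-1$ for $t\geq2$. Put $\varphi=0$ on $D$ and $\varphi=\Phi(s/\kappa)$ on the collar, and write $\varphi'=d\varphi/ds$. Then
\begin{equation} \label{slope}
\varphi'=\frac1\kappa\ \text{ where }\varphi\geq1,\qquad \varphi'\geq\frac{\delta}{2\kappa}\ \text{ where }\varphi\geq\delta\quad(0<\delta\leq1).
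\end{equation}
Let $m=\frac12\log\frac1\kappa$. On the domain $\{\varphi\leq m+1\}=\{s\leq\kappa(m+2)\}$, which shrinks to $D$ as $\kappa\to0$, we set
$$g_\kappa=e^{-2\varphi}g .$$

On the collar write $g_\kappa=dr^2+k_r$, where $r$ decreases with $s$ and equals $\kappa$ on $\{\varphi=m+1\}$. Here $k_r=e^{-2\varphi}h_s$. By (\ref{slope}), if $\kappa$ is small then $\partial_rk_r$ is positive definite wherever $\varphi\geq1$.

The rest of $M$ is a ball. Choose polar coordinates on it with centre $p_\kappa$ and radial coordinate $r\in[0,\kappa]$, continuing the coordinates of the collar. Extend $k_r$ to $0<r\leq\kappa$ so that $\partial_rk_r>0$ and so that, for very small $r$, $k_r$ is $r^2$ times the round metric. To do this, interpolate linearly from a sufficiently small round metric and smooth the two corners. This defines $g_\kappa$ on $M$, and (i) is clear. We put $\varphi=m+1$ on this last ball.

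The function $r^2$ is strictly $g_\kappa$-convex on $\{\varphi\geq1\}$, so this set contains no stationary net. Thus every stationary net has a point where $\varphi<1$.

\medskip
\textbf{2. Length of a net in the collar}

Let $\Gamma$ be a stationary net for $g_\kappa$. We regard it as an abstract graph, with $g_\kappa$-length measure $\mu$ and $g$-unit tangent vector $e$. Let $Y$ be a vector field along $\Gamma$ that is continuous, smooth on the edges, and supported in $\{\varphi<m+1\}$. The first variation formula says that
\begin{equation} \label{variation}
\int_\Gamma\big(Q_Y(e)-d\varphi(Y)\big)\,d\mu=0 .
\end{equation}

Take $Y=\zeta(s)\,w(\varphi)\nabla s$. Here $\zeta$ is a fixed cut-off, equal to $0$ for $s\leq-s_0/2$ and to $1$ for $s\geq0$. The function $w$ is non-increasing, equals $1$ on $[0,m]$ and vanishes near $m+1$. The term of $Q_Y(e)$ containing $w'$ is non-positive, so $Q_Y(e)\leq C$. Also $d\varphi(Y)=w\varphi'$. Therefore
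$$\int_{\{\varphi\leq m\}}\varphi'\,d\mu\leq C\mu(\Gamma).$$
By (\ref{slope}), $\mu\{\delta\leq\varphi\leq m\}\leq2C\kappa\,\mu(\Gamma)/\delta$. Taking $\delta=\kappa^{1/4}$, we find that the $g$-length of the part $\{\varphi\leq m\}$ of $\Gamma$ is at most
\begin{equation} \label{glength}
\Big(e^\delta+\frac{2C\kappa e^m}{\delta}\Big)\mu(\Gamma)=(1+o(1))\,\mu(\Gamma).
\end{equation}

\medskip
\textbf{3. Moving one piece of the net}

Suppose that (ii) or (iii) fails. Then for a sequence $\kappa\to0$ there are stationary nets $\Gamma_\kappa$ of length at most $L$. In case (iii) they are circles. Let $\Gamma'_\kappa$ be a connected component of the open subset $\{\varphi<m\}$ of the graph $\Gamma_\kappa$ that contains a point with $\varphi<1$.

Project the closure of $\Gamma'_\kappa$ to $D$ along the normal lines. The projection is $(1+o(1))$-Lipschitz. After passing to a subsequence, the images converge in the Hausdorff distance to a continuum $X\subset D$. By (\ref{glength}) and Go\l\k{a}b's semicontinuity theorem \cite[\S4.4]{AT}, $\HH(X)\leq L$. In case (iii) the Arzel\`a--Ascoli theorem shows that $X$ is the image of a path of length at most $L$. In both cases $X$ is movable. Let $V$ be a field as in the definition.

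On the collar write $V=a\nabla s+W$ with $W\perp\nabla s$. There is $c>0$ such that, for small $\kappa$, we have $Q_V(e)\leq-c$ on $\Gamma'_\kappa$, and $a\geq c$ at the points of $\Gamma'_\kappa$ where $s\geq0$.

Choose two smooth compactly supported functions $\beta,w:[0,\infty)\to[0,1]$, independent of $\kappa$. The first equals $1$ on $[0,1]$ and varies so slowly that $|\beta'|\,|W|\leq c/2$ near $X$. The second is non-increasing and equals $1$ on the support of $\beta$. For small $\kappa$ both supports lie in $[0,m)$. Define $Y$ on $\Gamma'_\kappa$ by
$$Y=V\ \text{ where }\varphi\leq1,\qquad Y=w(\varphi)\big(a\nabla s+\beta(\varphi)W\big)\ \text{ where }\varphi\geq1,$$
and put $Y=0$ on the rest of $\Gamma_\kappa$. This field is admissible in (\ref{variation}).

Where $\varphi\leq1$, the integrand on $\Gamma'_\kappa$ is $Q_V(e)-\varphi'a\leq-c$. Where $\varphi\geq1$, we use $\varphi'=1/\kappa$ and $w'\beta=0$ to write it as
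$$w\,Q_{a\nabla s}(e)+w\beta\,Q_W(e)+\frac1\kappa\Big(w'a\,ds(e)^2+w\beta'\,ds(e)\langle W,e\rangle-wa\Big).$$
This is at most $w\cdot(C-\frac{c}{2\kappa})$, which is non-positive for small $\kappa$. The part of $\Gamma'_\kappa$ where $\varphi<1$ has positive length, so the integral in (\ref{variation}) is negative. This contradiction proves Lemma \ref{collapse}.

\section{Spheres with only long closed geodesics}

Here we prove Theorem \ref{radius}, and with it Theorem \ref{main}. The dimension $n\geq2$ is fixed and $\delta>0$ is a small parameter.

\medskip
\textbf{1. A metric on the simplex}

Let $\Delta=\{(x_0,\dots,x_n):x_i>0,\ \sum x_i=1\}$ be the open simplex with vertices $e_0,\dots,e_n$. Put $A=\delta^{-1/2}$ and
$$u_i=x_i^\delta,\qquad u_{ij}=(x_i+x_j)^\delta\quad(i\neq j),\qquad g=\sum_i du_i^2+A^2\sum_{i<j}du_{ij}^2 .$$
The functions $u_i$ are $1$-Lipschitz and the functions $u_{ij}$ are $\frac1A$-Lipschitz. So it is cheap to make one coordinate very small, and expensive to make two of them very small at the same time.

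Let $F=\sum 1/x_i$ and
$$D=\{F\leq\delta^{-2/\delta}\}\subset\Delta .$$
For small $\delta$ this is a compact convex body with smooth boundary in the affine hull of $\Delta$. We regard $S^n$ as the one-point compactification of the affine hull. The closure of $S^n\setminus D$ is then a ball, and Lemma \ref{collapse} applies.

\medskip
\textbf{2. Distance to the boundary}

Let $x\in D$. Relabel so that $x_0$ is the smallest coordinate and $x_n$ is the largest. Consider the segment $x+t(e_n-e_0)$, $0\leq t<x_0$. It leaves $D$.

Along the segment $u_0$ decreases by at most $1$. The only other functions in the definition of $g$ that change are $u_n$, $u_{0j}$ and $u_{jn}$ with $0<j<n$. Each of them is the $\delta$-th power of a linear function that is at most $1$ and changes by a factor of at most $2$. So each has total variation at most $2^\delta-1\leq\delta$. Hence
\begin{equation} \label{inradius}
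\inr(D)\leq1+2nA\delta=1+2n\sqrt\delta .
\end{equation}

\medskip
\textbf{3. Contracting towards a vertex}

Let $V_k(x)=e_k-x$. Let $\lambda$ be one of the linear functions $x_i$ or $x_i+x_j$. Then $V_k\lambda=\lambda(e_k)-\lambda$ with $\lambda(e_k)\in\{0,1\}$, and
$$\mathcal L_{V_k}d(\lambda^\delta)=d\big(\delta\lambda^{\delta-1}(\lambda(e_k)-\lambda)\big)=-\Big(\delta+(1-\delta)\frac{\lambda(e_k)}{\lambda}\Big)\,d(\lambda^\delta).$$
It follows that $Q_{V_k}\leq-\delta g$ on all of $\Delta$.

We also have $V_kF=F-x_k^{-2}$. So $V_k$ points strictly out of $D$ at each boundary point where $x_k>\delta^{1/\delta}$, that is, where $u_k>\delta$. We conclude that a compact set $X\subset D$ that is not movable contains points $p_0,\dots,p_n$ with
\begin{equation} \label{facets}
u_k(p_k)\leq\delta,\qquad k=0,\dots,n .
\end{equation}

\medskip
\textbf{4. Length needed to reach all facets}

\begin{lemma} \label{star}
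As $\delta\to0$, a continuum in $D$ containing points as in (\ref{facets}) has $\HH\geq n+1-o(1)$, and a path through such points has length at least $2n-o(1)$.
\end{lemma}

\begin{proof}
Let $X$ be the continuum or the image of the path. We may assume that $\HH(X)\leq2n$. Then each $u_{ij}$ oscillates on $X$ by at most $2n/A=2n\sqrt\delta$.

Let $i,j,k$ be distinct. At the point $p_k$ we have $u_{ik}\leq u_i+u_k\leq u_{ij}+\delta$. Hence, everywhere on $X$,
$$u_{ik}\leq u_{ij}+\delta+4n\sqrt\delta .$$
Any pair of indices can be turned into any other by at most two such replacements of an index. At every point some $u_{ik}$ is at least $(n+1)^{-\delta}$. So for all $i\neq j$ we have on $X$
$$\max(u_i,u_j)\geq2^{-\delta}u_{ij}\geq2^{-\delta}\big((n+1)^{-\delta}-2\delta-8n\sqrt\delta\big)=:b,$$
and $b\to1$ as $\delta\to0$.

Thus the sets $X_k=X\cap\{u_k<b\}$ are pairwise disjoint. The $1$-Lipschitz function $u_k$ is at most $\delta$ at $p_k$ and at least $b$ at every other $p_j$. As $X$ is connected, $u_k(X_k)\supset[\delta,b)$. So $\HH(X_k)\geq b-\delta$, and $\HH(X)\geq(n+1)(b-\delta)$.

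A path visits the $n+1$ points in some order. Between two consecutive points $p_i$ and $p_j$ it spends length at least $b-\delta$ in each of $X_i$ and $X_j$. So its length is at least $2n(b-\delta)$.
\end{proof}

By Step 3 and Lemma \ref{star}, part (ii) of Lemma \ref{collapse} applies with $L=n+1-o(1)$, and part (iii) applies with $L=2n-o(1)$. Choose $\delta$ small, and then $\kappa$ small. By (\ref{raddiam}) and (\ref{inradius}), the radius of $g_\kappa$ is at most $1+o(1)$. Rescaling completes the proof of Theorem \ref{radius}.

\section{The two-dimensional sphere}

To prove Theorem \ref{surface} we need a disc for which the diameter after collapsing is substantially less than twice the radius. We find one in the hyperbolic plane $\mathbb H^2$ of curvature $-1$. Below $R$ is large, and $O(1)$ denotes quantities bounded independently of $R$.

\medskip
\textbf{1. The disc}

Take an ideal triangle with vertices $\xi_0,\xi_1,\xi_2$ and centre $o$. Let $H_k$ be the half-plane beyond the side opposite to $\xi_k$. Let $(s_k,u_k)$ be Fermi coordinates of this side: $u_k$ is the signed distance to it, positive in $H_k$, and $s_k$ is the position of the foot of the perpendicular, measured from the point nearest to $o$.

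Up to additive constants, the Busemann functions of the two ends of this side are $\log\cosh u_k\pm s_k$, and that of $\xi_k$ is $\log(\cosh u_k\cosh s_k+\sinh u_k)$. Their average is
$$f=\log\cosh u_k+\tfrac13\log(\cosh s_k+\tanh u_k).$$
By symmetry $f$ does not depend on $k$. Every point has $u_k\geq-1$ for some $k$, and
\begin{equation} \label{coarse}
f=u_k+\tfrac13|s_k|+O(1)\qquad\text{where }u_k\geq-1 .
\end{equation}
So $f$ is a proper convex function, and $D=\{f\leq R\}$ is a smooth convex disc. We regard it as a domain in $S^2$.

\medskip
\textbf{2. The diameter}

For $x\in D$ choose $k$ with $u_k\geq-1$, and write $u=u_k$, $S=|s_k|$. Then $\dist(x,o)\leq u+S+O(1)$. Increasing $u_k$ and using (\ref{coarse}), we get $\dist(x,\partial D)\leq R-u-S/3+O(1)$.

Take a second point, with coordinates $u',S'$. We bound the minimum in (\ref{raddiam}) by the average with weights $\frac14$ and $\frac34$. Up to $O(1)$, this is at most
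$$\tfrac14(u+u'+S+S')+\tfrac34\Big(2R-u-u'-\frac{S+S'}3\Big)=\tfrac32R-\frac{u+u'}2 .$$
Hence $d(g_\kappa)\leq\frac32R+O(1)$ for small $\kappa$.

\medskip
\textbf{3. Movable sets}

Let $A_k=\partial D\cap\{u_k\geq-1\}$. We claim that a compact set $X\subset D$ that misses some $A_k$ is movable.

Use the upper half-plane model, $z=x+iy$, with $\xi_k=\infty$ and the other two vertices at $\pm1$. Then $3f=\log(|z^2-1|^2/y^3)+\mathrm{const}$ and $\sinh u_k=(1-|z|^2)/(2y)$. For the Killing field $E=x\partial_x+y\partial_y$ we compute
$$3Ef=1+4\operatorname{Re}\frac1{z^2-1}=\frac{(|z|^2-1)(|z|^2+3)-4y^2}{|z^2-1|^2}.$$
If $Ef\leq0$, then $\sinh u_k\geq-2y/(|z|^2+3)\geq-1/\sqrt3$, so $u_k\geq-1$. Thus $E$ points strictly outward on $\partial D\setminus A_k$. Since $Q_E=0$, the field $E-t\nabla\dist(o,\cdot)^2$ with small $t>0$ shows that $X$ is movable.

\medskip
\textbf{4. Paths that are not movable}

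Such a path passes through points $z_k\in A_k$, $k=0,1,2$. After moving each $z_k$ by at most $1$ we may assume that $z_k\in H_k$. Let $w_k$ be the foot of the perpendicular from $z_k$ to $\partial H_k$, and let $S_k=|s_k(z_k)|$. By (\ref{coarse}), the perpendicular has length $R-S_k/3+O(1)$.

For $j\neq k$ the segment $z_jz_k$ crosses both $\partial H_j$ and $\partial H_k$. In a hyperbolic right triangle the hypotenuse is at least the sum of the legs minus $\log4$. Therefore
\begin{equation} \label{legs}
\dist(z_j,z_k)\geq2R-\frac{S_j+S_k}3+\dist(w_j,w_k)-O(1).
\end{equation}

The point $w_k$ is within $O(1)$ of the point at distance $S_k$ from $o$ on a ray $o\xi_i$ with $i\neq k$. By relabelling and reversing the path, we may assume that it visits $z_1,z_0,z_2$ in this order, and that the ray of $w_0$ is $o\xi_1$. The ray of $w_1$ is then a different one. So
$$\dist(w_1,w_0)\geq S_0+S_1-O(1),\qquad\dist(w_0,w_2)\geq|S_2-S_0|-O(1).$$
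By (\ref{legs}), the length of the path is at least
$$4R-\frac{S_1+2S_0+S_2}3+(S_0+S_1)+\frac{S_2-S_0}3-O(1)\geq4R-O(1).$$

Lemma \ref{collapse} now gives metrics on $S^2$ with $l\geq4R-O(1)$ and $d\leq\frac32R+O(1)$. Letting $R\to\infty$ proves Theorem \ref{surface}.

\section{Manifolds with only long closed geodesics}

We turn to Theorem \ref{general}. Let $n=\dim M\geq6$. We use three known results.
\begin{enumerate}[(a)]
\item A compact contractible smooth $n$-manifold with simply connected boundary is diffeomorphic to a ball \cite[\S9]{Mi}.
\item If $M$ is $(q-1)$-connected and $q\geq2$, then $M$ has a Morse function with one critical point of index $0$ and none of index $1,\dots,q-1$ \cite{Sm}.
\item If $M$ has a Morse function with $c_i$ critical points of index $i$, then some iterated barycentric subdivision of a smooth triangulation of $M$ has a discrete Morse function with $c_i$ critical $i$-simplices. This is due to B.~Benedetti \cite{Be}, following E.~Gallais \cite{Ga}.
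\end{enumerate}

If $M$ is a homotopy sphere, then by (a) the complement of an embedded disc is a ball, and Section 3 applies without change. So we assume that it is not. Poincar\'e duality then gives $q\leq n/2\leq n-3$.

There is a smooth triangulation $T$ of $M$ with a contractible subcomplex $K$ of dimension at most $q$ that contains the $(q-1)$-skeleton. For $q=1$ take a maximal tree. For $q\geq2$ use (b) and (c), and add to the $(q-1)$-skeleton the $q$-simplices that the discrete Morse function pairs with $(q-1)$-simplices. The resulting complex collapses to the critical vertex.

The domain $D$ will be a thin neighbourhood of the walls of the dual cell decomposition, with holes where the walls meet $K$. The walls become thinner towards the holes. A short net can then be pushed towards a hole, unless it touches the dual cells of at least $q+1$ vertices.

\medskip
\textbf{1. Smoothed barycentric coordinates}

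We identify simplices with their sets of vertices. Let $y=(y_v)$ be the barycentric coordinates on $M$, indexed by the vertices of $T$. Where $y_v>0$, put
$$P_v(y)=\sum_{\tau\in T\setminus K}\ \prod_{w\in\tau}\frac{y_w}{y_v},\qquad P(y)=\min_vP_v(y).$$
The minimum is attained when $y_v$ is a largest coordinate. The function $P(y)$ vanishes exactly on $K$. Let $\tau(x)$ be the simplex formed by the indices of the largest coordinates of $x\in M$. If $\tau(x)\notin K$, then $P(y)\geq1$ at $x$.

Fix a small $\alpha>0$. The constants in $O(\alpha)$ depend only on $T$. Let $x\in M$, and let $\xi$ be a vector tangent to the open simplex containing $x$, written in barycentric coordinates. Extend it to a smooth field $X_\xi$ near $x$, linearly in $\xi$. Since $y$ is smooth on each closed simplex, on a small closed neighbourhood of $x$ we have
\begin{equation} \label{local}
|X_\xi y-\xi|\leq\alpha|\xi|\ \text{ a.e.},\qquad|y-y(x)|\leq\alpha,\qquad y_v>y_w\ \text{ for }v\in\tau(x),\ w\notin\tau(x).
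\end{equation}

Cover $M$ by finitely many slightly smaller open neighbourhoods $U_j$ of points $x_j$, and put $\tau_j=\tau(x_j)$. Smooth $y$ by convolution in charts and a partition of unity. If the smoothing is fine enough, we get non-negative smooth functions $z=(z_v)$ that satisfy (\ref{local}) on each $\overline{U_j}$, with $2\alpha$ in place of $\alpha$. We may also assume that $|P(z)-P(y)|<\frac1{20}$. Put $t_v=\log z_v\in[-\infty,\infty)$. For fixed $v_0\in\tau_j$, the functions $t_v-t_{v_0}$, $v\in\tau_j\setminus\{v_0\}$, have independent differentials on $\overline{U_j}$.

Let $\sigma\subset\tau_j$ be a non-empty simplex of $K$. Multiply the coordinates of $y(x_j)$ outside $\sigma$ by $e^{-s}$ and renormalize. Let $\xi$ be the velocity of this motion at $s=0$. Every simplex outside $K$ has a vertex outside $\sigma$, so for $v\in\sigma$ the derivative of $P_v$ along $\xi$ is at most $-P_v$.

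For $v,w\in\sigma$ we have $X_\xi(t_v-t_w)=O(\alpha)$. We cancel these errors by adding a combination of the fields $X_{e_v-e_w}$, $v,w\in\sigma$, with smooth coefficients of size $O(\alpha)$. If $\alpha$ is small, the resulting field $V_{j,\sigma}$ on $\overline{U_j}$ satisfies, for all $v\in\sigma$,
\begin{equation} \label{fields}
\begin{aligned}
V_{j,\sigma}(t_v-t_w)&=0&&\text{for }w\in\sigma,\\
V_{j,\sigma}(t_v-t_w)&\geq\tfrac12&&\text{for }w\in\tau_j\setminus\sigma,\\
V_{j,\sigma}P_v&\leq-\tfrac1{10}&&\text{where }P_v\geq\tfrac15 .
\end{aligned}
\end{equation}
The last line holds for $P_v(z)$, and almost everywhere for $P_v(y)$.

\medskip
\textbf{2. The metric and the domain}

Call a vertex $v$ \emph{leading} at a point if $t_v\geq\max_wt_w-\theta$ there. Fix $\theta>0$ so small that all leading vertices at points of $U_j$ belong to $\tau_j$.

On $U_j$ choose a metric for which
\begin{equation} \label{metric}
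\Big|\sum c_v\,dt_v\Big|^2=\sum c_v^2\qquad\text{whenever }\sum c_v=0,
\end{equation}
with sums over $\tau_j$. Glue the dual metrics on $T^*M$ by a partition of unity. The resulting metric $g$ on $M$ satisfies (\ref{metric}) at every point, with sums over the leading vertices.

Choose a smooth function $\psi:\R\to(-1,1)$ with $\psi'>0$, $\psi(\frac12)=0$ and $\psi(\frac34)>1-\epsilon$. All the data chosen so far are now fixed, and $\eta>0$ is a small parameter. For vertices $v\neq w$ with $z_v>0$ put
$$G_{vw}=t_v-t_w-\eta\,\psi(P_v(z)),\qquad G_v=\min_{w\neq v}G_{vw},\qquad G=\min\{\eta,\max_vG_v\}.$$
Only indices with $t_v,t_w\geq\max t-O(\eta)$ affect $G$. So $G$ is Lipschitz, and is locally built from smooth functions by taking maxima and minima. Let
$$D_0=\{G\leq0\},\qquad F_v=\{G=G_v=0\}.$$
At a point of $D_0$, the inequality $G_v\leq0$ for a largest coordinate $z_v$ gives
\begin{equation} \label{half}
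P(z)\geq\tfrac12\quad\text{on }D_0 .
\end{equation}

We call a vector at a point $x\in\{G=0\}$ \emph{outward} if it has positive derivative on every $G_{vw}$ with $x\in F_v$ and $G_{vw}(x)=0$. For such pairs, $t_v$ and $t_w$ are within $2\eta$ of $\max t$.

From every $x\in D_0$ one can leave $D_0$ along a path of length at most $\eta$. Indeed, let $t_v$ be maximal at $x$, and let $\tau$ be the set of $w$ with $t_w\geq t_v-\theta/2$ at $x$. By (\ref{metric}), near $x$ the gradient of $t_v-\frac1{|\tau|}\sum_{w\in\tau}t_w$ has norm at most $1$, and it increases each $t_v-t_w$, $w\in\tau\setminus\{v\}$, at unit rate. After following it for time $\eta$ we have $G_v>0$.

\medskip
\textbf{3. Small subsets of $D_0$}

\begin{lemma} \label{alternative}
Let $\eta$ be sufficiently small, and let $X\subset D_0$ be a continuum of diameter at most $2q\eta$. Then one of the following holds.
\begin{enumerate}[(i)]
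\item $X$ contains $q+1$ points at pairwise distances at least $\sqrt2(1-\epsilon)\eta$.
\item There is a smooth field $V$ near $X$ such that $Q_V$ is negative definite on $X$ and $V$ is outward on $X\cap\{G=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A neighbourhood of $X$ of fixed size lies in some $U_j$. Let $\sigma\subset\tau_j$ be the set of $v$ for which $X$ meets $F_v$. Within distance $O(\eta)$ of $X$ we have $t_v\geq\max t-O(\eta)$ for all $v\in\sigma$. In particular, these vertices are leading there. Fix $x\in X$ and put $E=\frac12\nabla\dist(x,\cdot)^2$. If $\sigma$ is empty, then (ii) holds with $V=-E$.

Suppose that $\sigma$ is non-empty and not in $K$. Then it has at least $q+1$ vertices. The term $\tau=\sigma$ shows that $P_v(z)\geq1-O(\eta)>\frac34$ on $X$ for $v\in\sigma$. So for distinct $v,w\in\sigma$ the function $t_v-t_w$ is at least $(1-\epsilon)\eta$ on $X\cap F_v$ and at most $-(1-\epsilon)\eta$ on $X\cap F_w$. Its gradient has norm $\sqrt2$, and (i) follows.

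Suppose now that $\sigma\in K$. Let $H$ be the common kernel of the forms $d(t_v-t_w)$, $v,w\in\sigma$, and let $e_H$ denote the orthogonal projection of a vector $e$ to $H$. By (\ref{metric}), the map $(t_v)_{v\in\sigma}$ to $\R^\sigma/\R(1,\dots,1)$ is a Riemannian submersion near $X$. By (\ref{fields}), $V_{j,\sigma}$ is tangent to its fibres. So $Q_{V_{j,\sigma}}$ vanishes on $H^\perp$, and
$$Q_{V_{j,\sigma}}(e)\leq C|e_H|\,|e|$$
with $C>0$ independent of $\eta$ and $X$. By (\ref{fields}) and (\ref{half}) there is $c>0$, also independent of $\eta$ and $X$, with $V_{j,\sigma}\,\psi(P_v(z))\leq-c$ on $X$ for $v\in\sigma$. Put
$$V=V_{j,\sigma}-\frac{C^2}{\gamma}E_H-\gamma E,\qquad\gamma=\frac{c}{4q}.$$

At $x$ we have $E=0$ and $\nabla E=\mathrm{id}$. So for unit vectors $e$ at points of $X$,
$$Q_V(e)\leq C|e_H|-\frac{C^2}{\gamma}|e_H|^2-\gamma+O(\eta)\leq-\tfrac34\gamma+O(\eta)<0 .$$

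Consider a pair $v,w$ as in the definition of an outward vector at a point of $X$. Then $v\in\sigma$ and $w\in\tau_j$. If $w\notin\sigma$, then $VG_{vw}\geq\frac12-O(\eta)$. If $w\in\sigma$, then only the term $\gamma E$ changes $t_v-t_w$. Since $|E|\leq2q\eta$, we get
$$VG_{vw}\geq-2\sqrt2\,q\gamma\eta+c\eta-O(\eta^2)>0 .$$
This proves (ii).
\end{proof}

Fix such an $\eta$, and put
$$L_1=(1-2\epsilon)\frac{q+1}{\sqrt2}\,\eta,\qquad L_2=(1-2\epsilon)\sqrt2\,q\,\eta .$$
Both numbers are less than $2q\eta$. A continuum containing $q+1$ points at pairwise distances at least $\rho$ has $\HH\geq(q+1)\rho/2$, as one sees from the disjoint balls of radius $\rho/2$ around them. A path through these points has length at least $q\rho$. So alternative (ii) holds for all continua in $D_0$ with $\HH\leq L_1$, and for the images of all paths in $D_0$ of length at most $L_2$.

These sets form a compact family in the Hausdorff distance, and (ii) is an open condition. Hence each of them lies in one of finitely many compact sets $X_1,\dots,X_k$, each of which carries a field as in (ii).

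\medskip
\textbf{4. Smoothing the boundary}

We first construct a field $Z$ near $\{G\geq0\}$. On a set $U_j$ with $\tau_j\in K$ take the field $V_{j,\tau_j}$. If $\tau_j\notin K$, then $P(y)$ and $P(z)$ are at least $1-O(\alpha)>\frac12$ on $U_j$. So at each point of $U_j\cap\{G\geq0\}$ one coordinate $z_v$ is strictly larger than all the others, and only this $v$ has $G_v\geq0$. On the part of $U_j$ where $z_v$ is strictly largest, take the field $V_{j,\{v\}}$.

Glue these fields by a partition of unity to obtain $Z$. By (\ref{fields}) and (\ref{half}),
\begin{enumerate}
\item $Z$ is outward on $\{G=0\}$;
\item $P(z)$ decreases along $Z$ at rate at least $\frac1{10}$ wherever $P(z)\geq\frac15$;
\item $P(y)$ decreases along $Z$ at rate at least $\frac1{10}$ near $\{P(y)=\frac14\}$.
\end{enumerate}

Smooth $G$ by convolution and add a small constant, to get a smooth function $\tilde G\geq G$. Put $D=\{\tilde G\leq0\}\subset D_0$. If a field is outward on a compact part of $\{G=0\}$, then its derivative on $G$ is bounded below by a positive constant almost everywhere near that part. Such a bound passes to $\tilde G$ when the approximation is fine enough.

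We apply this to $Z$ and to the fields on $X_1,\dots,X_k$. It follows that $\partial D$ is smooth and that $Z$ points strictly out of $D$. It also follows that all continua in $D$ with $\HH\leq L_1$, and the images of all paths in $D$ of length at most $L_2$, are movable. By Step 2, $\inr(D)\leq\eta$.

\medskip
\textbf{5. The complement is a ball}

Let $B$ be the closure of $M\setminus D$ and let $N=\{P(y)\leq\frac14\}$. By (\ref{half}), $N$ lies in the interior of $B$. Outside $N$ we have $P(z)\geq\frac15$. By (1)--(3), the trajectories of $Z$ fill the closure of $B\setminus N$, and each of them runs from $\partial B$ to $\partial N$, crossing both once. So $\partial B$ is homeomorphic to $\partial N$, and $B$ deformation retracts to $N$.

At a point $x\in N\setminus K$ we have $\tau(x)\in K$ and $P(y)>0$. The field $X_\xi$ of Step 1, taken at $x$ with $\sigma=\tau(x)$, decreases $P(y)$ at a definite rate on a small neighbourhood of $x$. Gluing these fields and following the flow, we get a homeomorphism $N\setminus K\cong\partial N\times(0,\frac14]$ with $P(y)$ as the second coordinate.

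In particular, the inclusion into $N$ of any smaller positive sublevel set of $P(y)$ is a homotopy equivalence. For a small enough level this inclusion factors through a regular neighbourhood of $K$, which is contractible. So $N$ is contractible. Since $K$ has codimension at least $3$, general position shows that $N\setminus K$ is simply connected, and hence so is $\partial N$. By (a), $B$ is diffeomorphic to a ball.

Lemma \ref{collapse} now applies to $D$. It gives metrics on $M$ with $\rad\leq\eta+o(1)$, $\lnet\geq L_1$ and $l\geq L_2$. Since $\epsilon$ was arbitrary, Theorem \ref{general} follows by rescaling.

\end{document}
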